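\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\H{\mathbb H}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\X{{\bf X}}
\def\N{\mathcal N}
\def\cR{\mathcal R}
\def\rh{{\bf H}_{\R}}
\def\ch{{\bf H}_{\C}}
\def\h{{\bf H}_{\H}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\PSL}{\mathrm{PSL}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Quasi-Fuchsian Spaces of Infinite Topological Type}
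\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a closed surface group of large genus, or a free group of large rank. We show that $\Gamma$ is the fundamental group of infinitely many pairwise non-homeomorphic convex cocompact hyperbolic $4$-manifolds. So the quasi-Fuchsian space of $\Sp(1,1)$ has infinitely many components, even modulo the mapping class group. For $\Sp(2,1)$, and for the isometry group of every rank one symmetric space of dimension at least four, the space of convex cocompact representations of such a surface group has infinite dimensional mod $2$ cohomology.

Further, we prove that the intersection number of two singular surfaces in a hyperbolic $4$-manifold is at most a universal constant times the product of their Euler characteristics. This settles a conjecture of Kapovich. We show that the largest self-intersection number of a quasi-Fuchsian surface of genus $g$ has order exactly $g^2$.
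\end{abstract}
\maketitle

\section{Introduction}
Let $\X$ be a rank one symmetric space of non-compact type, and let $G$ be the identity component $\Isom_0(\X)$ of its isometry group, or a finite cover of it. For a torsion-free hyperbolic group $\Gamma$, the convex cocompact representations form an open subset $\cR(\Gamma,G)$ of $\Hom(\Gamma,G)$. Let $\Sigma_g$ be a closed oriented surface of genus $g\geq2$. When $\Gamma=\pi_1(\Sigma_g)$, the quotient $\cR(\Gamma,G)/G$ is the \emph{quasi-Fuchsian space} of $G$. A basic problem is to describe this space globally.

When $G=\PSL(2,\R)$, it consists of two copies of the Teichm\"uller space. When $G=\PSL(2,\C)$, it is a cell by the theorem of Bers. Fenchel-Nielsen coordinates were extended to $\SU(2,1)$ by Parker and Platis \cite{pp}, and to $\Sp(2,1)$, $\Sp(1,1)$ and $\mathrm{PGL}(2,\H)$ by Gongopadhyay and Kalane \cite{gk}. These coordinates count the degrees of freedom of a representation. They do not say which values belong to discrete groups, and the global structure of the space is left open in \cite{gk}.

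The best studied case in higher dimensions is that of $\Sp(1,1)$, which acts on $\h^1\cong\rh^4$. Gromov, Lawson and Thurston \cite{glt}, Kuiper \cite{ku} and Kapovich \cite{ka1} found hyperbolic structures on non-trivial plane bundles over surfaces, and \cite{glt} also contains surface groups with wildly knotted limit sets. So the number of components of the quasi-Fuchsian space is unbounded as $g$ grows. For a fixed group, the known results point towards finiteness. In dimension three, only finitely many compact orientable hyperbolizable manifolds have a given fundamental group, see \cite{cm}. In dimension four, Kapovich \cite{ka2} bounded the self-intersection number of the surface in terms of $g$. In every dimension, Belegradek \cite{be} showed that there are only finitely many tangential homotopy types.

\medskip The main result of this paper is that finiteness fails.

\begin{theorem}\label{main}
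There is a number $g_0$ with the following property. Let $\Gamma$ be a closed orientable surface group of genus at least $g_0$, or a free group of finite rank at least $g_0$. Then there are infinitely many convex cocompact representations $\rho_k:\Gamma\to\Sp(1,1)$ such that the manifolds $\rh^4/\rho_k(\Gamma)$ are pairwise non-homeomorphic. The space $\cR(\Gamma,\Sp(1,1))$ has infinitely many components modulo $\Aut(\Gamma)$.
\end{theorem}

Kleinian groups whose limit sets are wild Cantor sets were constructed by Bestvina and Cooper \cite{bc}, see also \cite{ma}, \cite{ka3}. That construction uses tangent balls and parabolic elements. The proof of Theorem \ref{main} shows that parabolic elements are not needed.

\begin{corollary}\label{wild}
Both $\SO_0(4,1)$ and $\PU(2,1)$ contain convex cocompact free groups whose limit sets are wild Cantor sets in $S^3$. In particular, these groups are not Schottky groups.
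\end{corollary}

The manifolds in Theorem \ref{main} are distinguished by knotting in the $3$-sphere at infinity. There is no such knotting in the $7$-sphere $\partial\h^2$. Nevertheless, the examples can still be detected in the cohomology of the representation space.

\begin{theorem}\label{rankone}
Let $\X$ be a rank one symmetric space of non-compact type and of real dimension at least four. Let $G$ be $\Isom_0(\X)$, or $\SU(n,1)$ if $\X=\ch^n$, or $\Sp(n,1)$ if $\X=\h^n$. Let $\Gamma=\pi_1(\Sigma_g)$, with $g$ larger than a universal constant.
\begin{enumerate}
\item The cohomology $H^*(\cR(\Gamma,G);\Z/2)$ is infinite dimensional.
\item If $\X$ is neither $\ch^2$ nor $\ch^3$, the same holds for $\cR(\Gamma,G)/\Aut(\Gamma)$.
\item If $\X=\rh^4$ or $\X=\ch^2$, the quasi-Fuchsian space has infinitely many components.
\end{enumerate}
\end{theorem}

In particular, $\cR(\pi_1(\Sigma_g),\Sp(2,1))$ is not homotopy equivalent to a finite complex. So no choice of coordinates describes it by finitely many polynomial equations and inequalities. In large genus, the two classical cases $\X=\rh^2$ and $\X=\rh^3$ are the only ones in which $\cR(\Gamma,G)$ has finite type.

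\medskip Our construction also determines the size of the basic numerical invariant of a surface group in $\Sp(1,1)$. Let $E(g)$ be the maximum of $|[\Sigma_g]\cdot[\Sigma_g]|$ over all complete oriented real hyperbolic $4$-manifolds homotopy equivalent to $\Sigma_g$. For plane bundles the bound $2g-2$ was conjectured in \cite{glt}; that conjecture is not addressed here. In general, Kuiper found examples in which the ratio of the self-intersection number to $2g-2$ tends to $2/\sqrt3$, see \cite[Remark 1.9]{ka2}. In the other direction, Kapovich \cite[Theorem 1.2]{ka2} bounded the intersection number of two incompressible surfaces by a very rapidly growing function of their genera. He conjectured that incompressibility can be dropped \cite[Conjecture 1.13]{ka2}, and he expected a bound linear in each Euler characteristic \cite{ka3}. We prove both statements.

\begin{theorem}\label{bilinear}
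There is a universal constant $C$ such that, for every complete oriented real hyperbolic $4$-manifold $M$ and all continuous maps $f_i:\Sigma_{g_i}\to M$ with $g_1,g_2\geq2$,
$$|f_{1*}[\Sigma_{g_1}]\cdot f_{2*}[\Sigma_{g_2}]|\leq C\,|\chi(\Sigma_{g_1})|\,|\chi(\Sigma_{g_2})|.$$
\end{theorem}

This order of growth is attained by the self-intersection number of a single surface that carries the whole fundamental group.

\begin{theorem}\label{quadratic}
There are constants $c,C>0$ such that $cg^2\leq E(g)\leq Cg^2$ for all large $g$. The lower bound is attained by convex cocompact representations into $\Sp(1,1)$.
\end{theorem}

The idea of the construction is as follows. Let $\gamma$ be a loxodromic isometry. We associate a convex cocompact manifold to a polygonal link in the ideal boundary $S^1\times S^2$ of $\rh^4/\langle\gamma\rangle$. The fundamental group depends only on the number of edges and on the genera of some auxiliary surfaces. The ideal boundary, however, contains the exterior of the link. We then let $\langle\gamma\rangle$ approach a parabolic group of rank two. One polygon in a thickened torus now gives infinitely many links in $S^1\times S^2$, related by Dehn surgery.

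Several ingredients come from earlier work. Placing balls along a polygon, and reading an Euler number from its self-linking, is the method of \cite{glt} and \cite{ku}. Groups generated by cycles of involutions are used in \cite{agg}, and Legendrian polygons in \cite{dg}. The convergence of cyclic groups to rank two groups is due to J{\o}rgensen \cite{jo}; Anderson and Canary \cite{ac} used it to change homeomorphism types in dimension three. The proof of Theorem \ref{bilinear} follows the thick-thin strategy of \cite{ka2}. Its new ingredient is a uniform estimate for linking numbers in the thin part.

\medskip The paper is organized as follows. Section \ref{prel} collects the results that we quote. The manifolds are constructed in Section \ref{poly}, and the polygons in Section \ref{torus}. We prove Theorem \ref{main} and Corollary \ref{wild} in Section \ref{pmain}, and Theorem \ref{rankone} in Section \ref{prank}. Theorems \ref{bilinear} and \ref{quadratic} are proved in Sections \ref{pbil} and \ref{pquad}.

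\medskip We have not estimated $g_0$. We do not know in which degree the cohomology is infinite for $\Sp(2,1)$, nor whether Theorem \ref{main} holds for $\SU(2,1)$.

\section{Preliminaries}\label{prel}
The letter $C$ denotes a positive constant that may change from line to line. It is universal unless a dependence is indicated.

\subsection{Convex cocompact representations}\label{cc}
A representation $\rho:\Gamma\to\Isom(\X)$ is \emph{convex cocompact} if its orbit maps are quasi-isometric embeddings. Let $\overline\X=\X\cup\partial\X$, and let $\Lambda$ be the limit set. A discrete faithful $\rho$ is convex cocompact exactly when $\overline M_\rho=(\overline\X\setminus\Lambda)/\rho(\Gamma)$ is compact \cite{bo}. We write $Y_\rho=\partial\overline M_\rho$. We use the following standard facts.

(a) The quasi-isometry constants are locally uniform in $\rho$. The homeomorphism type of $Y_\rho$, together with its $\Gamma$-cover $\partial\X\setminus\Lambda$, is locally constant in $\rho$. See \cite{gw}.

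(b) The group $\Aut(\Gamma)$ acts freely and properly discontinuously on $\cR(\Gamma,G)$. Indeed, the representations are faithful. If $\rho$ and $\rho\circ\varphi$ lie in a given compact set, then by (a) the automorphism $\varphi$ takes the generators to words of bounded length.

(c) Let $\overline M$ be a compact connected manifold with boundary, with charts onto open subsets of $\overline\X$ whose transition maps are isometries. Then $\overline M=\overline M_\rho$ for a convex cocompact representation $\rho$ of $\pi_1(\overline M)$. To see this, note that a Cauchy sequence in the interior cannot approach a boundary point. So the interior is complete and equals $\X/\rho(\pi_1(\overline M))$. A small neighbourhood of a boundary point lifts to an open subset of $\overline\X$ that is disjoint from its translates. Hence $\overline M$ is an open subset of $\overline M_\rho$. Being compact, it is all of $\overline M_\rho$.

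\subsection{Segments and involutions}
In this subsection and the next, $\X$ is $\rh^4$ (the \emph{real case}) or $\ch^2$ (the \emph{complex case}). We use the upper half-space, or the Siegel domain $\{(\zeta,w)\in\C^2:\Re(w)>|\zeta|^2\}$. Then $\partial\X=\N\cup\{\infty\}$, where $\N$ is $\R^3$ or the Heisenberg group. The elements of $\Isom_0(\X)$ that fix $\infty$ are the \emph{similarities} of $\N$.

A \emph{plane} is a totally geodesic copy of $\rh^2$, totally real in the complex case. We scale the metric so that planes have curvature $-1$. A plane through $\infty$ meets $\N$ in a \emph{line}. In the real case this is a Euclidean line. In the complex case it is a horizontal lift of a Euclidean line in the $\zeta$-plane. Segments and rays are understood to lie on lines.

For $v\in\N$ and $s>0$, let $B(v,s)\subset\overline\X$ be the closed Euclidean half-ball of centre $v$ and radius $s$, or the Heisenberg translate by $v$ of $\{|w|\leq s^2\}$.

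\begin{lemma}\label{inv}
Given two distinct rays from $v$, there is an orientation-preserving isometric involution of $\X$ that interchanges $B(v,s)$ with the closure of its complement, and takes the point at distance $u$ from $v$ on either ray to the point at distance $s^2/u$ on the other. In the complex case it is anti-holomorphic.
\end{lemma}
\begin{proof}
In the real case, compose the inversion in the sphere with the reflection that interchanges the rays. In the complex case, take $v=0$. The rays are $u\mapsto(ue^{i\alpha},u^2)$ and $u\mapsto(ue^{i\beta},u^2)$. The involution is $(\zeta,w)\mapsto(s^2e^{i(\alpha+\beta)}\bar\zeta/\bar w,\ s^4/\bar w)$.
\end{proof}

\subsection{Spindles}
Let $\Pi$ be a plane. The transvections along its geodesics generate a subgroup $G_\Pi\cong\SO_0(2,1)$ of $\Isom_0(\X)$. The orthogonal projection extends to a continuous $G_\Pi$-equivariant map $p:\overline\X\to\overline\Pi$. Over $\Pi$ it is a bundle of closed discs, and over $\partial\Pi$ it is one-to-one.

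Let $J\subset\partial\Pi$ be an open arc, and let $\alpha$ be the geodesic joining its ends. For $d>0$, the \emph{spindle} $U_d(J)$ is the union of $J$ with the $p$-preimage of the set of points of $\Pi$ that lie on the side of $J$, at distance at least $d$ from $\alpha$. In the real case, if $J$ is a ray, then $U_d(J)$ is the round cone about $J$ of half-angle $\arcsin(1/\cosh d)$, without its apex. So if $J$ is a bounded segment, $U_d(J)$ is the solid of revolution bounded by circular arcs that meet $J$ at its ends at this angle.

\subsection{Three-manifolds}\label{three}
We need three theorems.

(a) Let $Z$ be a compact connected orientable $3$-manifold whose boundary is empty or consists of tori. Every non-empty link in $Z$ is homotopic to a link whose exterior is hyperbolic of finite volume. This is \cite[Theorem 1.1]{my}, combined with Thurston's hyperbolization theorem.

(b) Let $E$ be hyperbolic of finite volume. Let $E_k$ be obtained by filling some of its cusps, along slopes that leave every finite set. For large $k$ the manifold $E_k$ is hyperbolic and $\vol(E_k)<\vol(E)$. Moreover $\vol(E_k)\to\vol(E)$. See \cite[Chapters 5 and 6]{th}.

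(c) Suppose that a closed orientable $3$-manifold is cut by incompressible tori into hyperbolic and Seifert pieces. Then its simplicial volume is a fixed positive multiple of the total volume of the hyperbolic pieces \cite{so}. The simplicial volume is a homotopy invariant, and is additive under connected sum.

\subsection{The Smith inequality}
Let a finite $2$-group $\Theta$ act on a metrizable space $Z$ of finite covering dimension. Then, in \v Cech cohomology,
\begin{equation}\label{smith}
\sum_i\dim H^i(Z^\Theta;\Z/2)\leq\sum_i\dim H^i(Z;\Z/2).
\end{equation}
For $\Theta=\Z/2$ see \cite[Section III.7]{br}; the general case follows by induction. The space $\cR(\Gamma,G)$ is open in a real algebraic set. So it is locally contractible, and its \v Cech and singular cohomology agree. The same holds for $\cR(\Gamma,G)/\Aut(\Gamma)$.

\section{Polygons and Hyperbolic Manifolds}\label{poly}
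Let $\X$ be $\rh^4$ or $\ch^2$. Let $\gamma$ be a similarity of ratio $\lambda>1$, with fixed point $o\in\N$. Put
$$Q=(\overline\X\setminus\{o,\infty\})/\langle\gamma\rangle\cong S^1\times B^3,\qquad W=\partial Q\cong S^1\times S^2.$$

\begin{definition}
A \emph{polygon} is an embedded circle in $W$ whose preimage in $\N$ is a single chain of segments $[v_i,v_{i+1}]$, $i\in\Z$, with $v_{i+n}=\gamma v_i$. We take the number $n$ of edges to be even, adding a vertex if necessary.
\end{definition}

Thus a polygon generates $\pi_1(W)$. In the real case, carry a unit normal vector along the chain as follows. Keep it constant on each edge. At each vertex, apply the smallest rotation that takes the incoming direction to the outgoing one. After one period, the result differs from the direction of the $\gamma$-image of the initial vector by an angle, which we call the \emph{twist}. The polygon is \emph{untwisted} if the twist is zero modulo $2\pi$. The normal field then descends to the \emph{parallel framing} of the polygon. In the complex case every polygon is considered untwisted.

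If a link $K$ has two components, we regard it as the null-homologous cycle $K_1-K_2$. Its push-off along the parallel framing is denoted by $K^+$.

\begin{definition}
In the real case, let $0<\eta<1$. A link of polygons is \emph{$\eta$-thick} if every edge $e$ of its preimage in $\R^3$ satisfies the following conditions. The two adjacent edges have length at least $\eta|e|$ and make angles at least $\eta$ with $e$. All other edges are at distance at least $\eta|e|$ from $e$.
\end{definition}

\begin{prop}\label{build}
Let $K\subset W$ be a link of one or two untwisted polygons, with exterior $E$. There is a number $g(K)$ such that, for every $g\geq g(K)$, there is a convex cocompact representation $\rho:\Gamma\to\Isom_0(\X)$ with the following properties.
\begin{enumerate}
\item If $K$ has one component, $\Gamma$ is free of rank $2g+1$. If it has two, $\Gamma=\pi_1(\Sigma_g)$.
\item The manifold $Y_\rho$ is obtained by gluing two copies of $E$, along their boundary tori, to circle bundles over surfaces of negative Euler characteristic. If $\Gamma=\pi_1(\Sigma_g)$, each copy of $\pi_1(E)$ maps onto a cyclic subgroup of $\Gamma$ generated by a non-separating simple curve.
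\item The representation lifts to $\Sp(1,1)$ in the real case, and to $\SU(2,1)$ in the complex case.
\item In the real case with two components, $[\Sigma_g]\cdot[\Sigma_g]=\pm2\lk(K,K^+)$.
\end{enumerate}
In the real case, if $K$ is $\eta$-thick and has $n$ edges in all, one can take $g(K)\leq C(\eta)n$.
\end{prop}

The proof occupies the rest of this section. The last assertion is essential, because its bound does not depend on $\gamma$.

\subsection{Joining two copies of $Q$}
For each polygon, choose radii $s_i$ with $s_{i+n}=\lambda s_i$. Take them so small that all the half-balls $B_i=B(v_i,s_i)$ are disjoint, and that each meets only the two edges at its centre. For a thick link we take $s_i=\eta^2|v_{i+1}-v_i|/10$. Every edge not containing $v_i$ is then at distance at least $10s_i$ from $v_i$, so both conditions hold.

The frontier of $B_i$ in $\overline\X$ is a closed $3$-ball, which we call a \emph{face}. Let $b_i$ and $a_i$ be the points where the incoming and the outgoing edge meet this face. Let $r_i$ be the involution of Lemma \ref{inv} for these two edges. It interchanges $a_i$ and $b_i$, and $r_{i+n}=\gamma r_i\gamma^{-1}$.

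Let $Q^\circ$ be $Q$ with the relative interiors of the half-balls removed. Take two copies of $Q^\circ$. Glue each face of the first copy to the same face of the second by the corresponding $r_i$. The result is a compact manifold $\overline M'$ with charts in $\overline\X$. A loop crosses an even number of faces, so the holonomy lies in $\Isom_0(\X)$. The standard orientations of the two copies fit together.

The truncated edges $[a_i,b_{i+1}]$ of the two copies join up to form closed curves in $\partial\overline M'$. Since $n$ is even, each polygon gives two curves $c$ and $c'$. Each of them runs through the edges in order, changing copy at every vertex.

\subsection{Neighbourhoods of the curves}
\begin{lemma}\label{nbhd}
Each curve $c$ develops homeomorphically onto an open arc $J$ in the boundary of a plane $\Pi$. Its holonomy $h$ is a translation in $G_\Pi$, of some length $\ell$. For large $d$, the curves have pairwise disjoint neighbourhoods in $\overline M'$ of the form $U_d(J)/\langle h\rangle$. For an $\eta$-thick link, $\ell\leq C(\eta)n$ and one can take $d=d(\eta)$.
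\end{lemma}
\begin{proof}
Start the development on $[a_0,b_1]$. The subsequent pieces are $r_1\cdots r_m[a_m,b_{m+1}]$. By Lemma \ref{inv}, the map $r_i$ takes $[a_i,v_{i+1}]$ into $[b_i,v_i)$ and preserves the direction of travel. By induction the pieces follow one another inside $[b_1,v_1)$. The same holds in the backward direction. So $c$ develops onto an open segment $J\subset[v_0,v_1]$.

The holonomy $h=r_1\cdots r_n\gamma$ preserves $J$ and has no fixed point in it. Hence it preserves the plane $\Pi$ whose boundary contains $J$, and acts on $\Pi$ as a translation. In the complex case, a holomorphic isometry is determined by its restriction to $\Pi$, so $h\in G_\Pi$. In the real case, the inversion in $B_i$ preserves each half-plane bounded by a line through $v_i$. The reflection that interchanges the two edges acts on their normal vectors as the smallest rotation used to define the twist. So $h$ rotates the normal directions of $\Pi$ by the twist, up to sign. Thus again $h\in G_\Pi$.

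The developing map identifies a neighbourhood of $c$ with a neighbourhood of $J/\langle h\rangle$. The compact neighbourhoods $U_d(J)/\langle h\rangle$ decrease to $J/\langle h\rangle$. This gives the required neighbourhoods for large $d$.

Now let the link be $\eta$-thick. Starting the development on any edge $e$ gives a segment $J_e\subset e$. The map $r_i$ interchanges the segments of the two edges at $v_i$, and hence their spindles. Choose $d$ so that the spindle angle is $\eta/10$. Then $U_d(J_e)$ lies within distance $\eta|e|/10$ of $e$, and inside the cones of half-angle $\eta/10$ about $e$ at both of its vertices. So the spindles of distinct edges are disjoint, and each meets only the two half-balls at its ends. Their parts outside the half-balls fit together to form embedded copies of $U_d(J)/\langle h\rangle$.

Finally, give an interval $(u_0,u_1)$ the metric $\big((u-u_0)^{-1}+(u_1-u)^{-1}\big)\,du$. Then $\ell$ is the sum of the lengths of the truncated edges, each measured in its own $J_e$. The segment $J_e$ extends at least $s_i/2$ into each adjacent half-ball $B_i$, and $s_i\geq\eta^3|e|/10$. So each truncated edge has length at most $2\log(20/\eta^3)$.
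\end{proof}

\subsection{Attaching surfaces}
For $m\geq1$, define $u>0$ by
$$\sinh u\,\sinh(\ell/8m)=\cos(\pi/4m).$$
Consider the hyperbolic quadrilateral with three right angles and one angle $\pi/4m$, whose sides opposite to the acute angle have lengths $\ell/8m$ and $u$. From $8m$ copies of it we form an annulus. One boundary component is a geodesic of length $\ell$. The other has $4m$ equal sides, meeting at angles $\pi/2m$. Gluing these sides in the usual pattern gives a hyperbolic surface $S$ of genus $m$. Its boundary is a geodesic of length $\ell$, with an embedded collar of width $u$. We have $u>d$ for all $m\geq C(d)(1+\ell)$.

Let $S_d$ be $S$ with the open collar of width $d$ removed. Realize $\pi_1(S)$ in $G_\Pi$, with $h$ as boundary element and with the universal cover of $S$ on the side of $J$. Then $p^{-1}(\widetilde S_d)/\pi_1(S)$ is a compact disc bundle over $S_d$. Near its part over $\partial S_d$, it agrees with $U_d(J)/\langle h\rangle$. So we may remove $U_d(J)/\langle h\rangle$ from $\overline M'$ and put this bundle in its place.

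We do this for all the curves, using the same $S$ for $c$ and $c'$. The result is a compact manifold with charts in $\overline\X$. By Section \ref{cc}(c), it equals $\overline M_\rho$ for a convex cocompact $\rho$. Interchanging the two copies of $Q^\circ$ extends to an isometric involution $\sigma$ of $\overline M_\rho$. It preserves the orientation, and is anti-holomorphic in the complex case.

\subsection{Proof of Proposition \ref{build}}
(1) Join $b_i$ to $a_i$ by an arc in the face that is reversed by $r_i$; in the real case take the geodesic. These arcs and the truncated edges form a copy of $K$ in $\partial Q^\circ\cong W$. Choose a singular annulus $A\to Q^\circ$ bounded by this copy. If $K$ is connected, we take it to be one of the two boundary circles. The map $A\to Q^\circ$ is a homotopy equivalence.

Glue two copies of $A$ along the arcs by the maps $r_i$. This gives a surface $F$ and a homotopy equivalence $F\to\overline M'$. Since the arcs are reversed, giving both copies of $A$ the same orientation orients $F$. The curves $c,c'$ are boundary components of $F$. Up to homotopy, the replacement made above attaches a copy of $S$ to each of them.

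So $\overline M_\rho$ is homotopy equivalent to an oriented surface of Euler characteristic $\sum_j(2-n_j-4m_j)$, where $j$ runs over the polygons. The surface is closed if there are two polygons, and has two boundary circles otherwise. This gives (1) with
$$g=\tfrac12\sum n_j-1+2\sum m_j.$$
We can increase the $m_j$ freely, and we can change the parity of $g$ by trisecting an edge. So all large $g$ occur. For a thick link, Lemma \ref{nbhd} shows that all $g\geq C(\eta)n$ occur.

\medskip (2) Let $V$ be a tubular neighbourhood of a polygon in $W$ that contains the balls at its vertices. Foliate the complement of the polygon in $V$ by meridian circles, so that they are circles of latitude on the boundary spheres of the balls, with poles $a_i,b_i$. Each $r_i$ interchanges the poles. So after an isotopy it preserves the foliation.

Hence the part of $\partial\overline M'$ that comes from the two copies of $V$, with neighbourhoods of $c$ and $c'$ removed, is a circle bundle. Its fibre is a meridian of $c$ and of $c'$. The fibres of the attached circle bundles over $S_d$ are also meridians. The union is therefore a circle bundle over a connected surface, of Euler characteristic $2-n_j-4m_j<0$. The rest of $Y_\rho$ consists of two copies of $E$. The image of each $\pi_1(E)$ is generated by the core of a copy of $A$. In the closed surface this core is non-separating, because the other copy of $A$ joins its two sides.

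\medskip (4) The group $G_\Pi$ does not rotate the normal directions of $\Pi$. So, topologically, we have attached $S\times D^2$ along each curve, with the parallel framing. Push each $S$ off itself in the $D^2$ direction. The boundary of the push-off runs along $K^+$. We continue it across each face by an arc of a circle through $b_i$ and $a_i$ in the ideal boundary of the face. This arc is reversed by $r_i$ and is disjoint from the geodesic arc chosen in (1).

Filling in by two copies of an annulus $A^+$, we get a second representative of $[\Sigma_g]$. The two representatives meet only inside the copies of $Q^\circ$. Each copy contributes $A\cdot A^+=\pm\lk(K,K^+)$. The two signs agree, since $\sigma$ preserves the orientations of both the manifold and the surface.

\medskip (3) There is nothing to prove for a free group. In the real case, the obstruction to lifting to $\Sp(1,1)=\mathrm{Spin}_0(4,1)$ is the class $w_2(\overline M_\rho)$. Its value on $[\Sigma_g]$ is the self-intersection number modulo $2$, which vanishes by (4). In the complex case, the obstruction lies in $H^2(\Sigma_g;\Z/3)$ and changes sign under complex conjugation. The representation $\rho\circ\sigma_*$ is conjugate to $\bar\rho$, and $\sigma$ preserves $[\Sigma_g]$. So the obstruction equals its negative, and vanishes. \qed

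\section{Links in a Thickened Torus}\label{torus}
Let $a\geq3$ be an integer and let $\T=\R^2/(a\Z)^2$. We use coordinates $(x,y,z)$ on $\T\times\R$. A \emph{lattice link} is a link $L$ of one or two components, made of unit edges of the grid $\Z^3$, each component being homotopic to the positively oriented $y$-circle. Let $L^*=L+(\frac12,\frac12,\frac12)$. This is the push-off of $L$ along a constant vector field. As before, a link with two components is regarded as the null-homologous cycle $L_1-L_2$.

\begin{lemma}\label{wrap}
There are universal constants $\eta$ and $C$ with the following property. Let $L\subset\T\times(-H,H)$ be a lattice link with $n$ edges. For all large $k$, there are a similarity $\gamma_k$ of $\R^3$ and an $\eta$-thick link $K_k$ of untwisted polygons for $\gamma_k$, with at most $Cn$ edges, such that:
\begin{enumerate}
\item The exterior of $K_k$ is obtained from the exterior of $L$ in $\T\times[-H,H]$ by filling both tori $\T\times\{\pm H\}$ along the slope $(-1,k)$.
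\item If $L$ has two components, then $|\lk(K_k,K_k^+)-\lk(L,L^*)|\leq Cn$.
\end{enumerate}
\end{lemma}
\begin{proof}
Identify $\R^3$ with $\R\times\C$ by $(x,y,z)\mapsto(x,z+iy)$. Put $R=ka/2\pi$, $D=k^2$ and $o=(-D,-R)$. For $R>H$, define on $\R^2\times[-H,H]$
$$\Phi_k(x,y,z)=o+e^{(x+y/k)/D}\big(D,\ (R+z)e^{iy/R}\big).$$
As $k\to\infty$, the map $\Phi_k$ tends to the identity on compact sets, together with its derivatives. Let $\gamma_k$ be the similarity with centre $o$ and ratio $e^{a/(kD)}$ that rotates the $\C$ factor by $2\pi/k$. Then
$$\Phi_k(x,y+a,z)=\gamma_k\Phi_k(x,y,z),\qquad \Phi_k(x+a,y,z)=\gamma_k^k\Phi_k(x,y,z).$$

The angle between $\Phi_k-o$ and the axis of rotation determines $z$. It follows that the fibres of $\Phi_k$ are the orbits of the translation by $(-a,ka,0)$. So $\Phi_k$ induces an embedding of $\T\times[-H,H]$ in $W$. Its image is the region between two round cones about the axis. The complement consists of two solid tori. Their meridians are circles about the axis, and these have slope $(-1,k)$.

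Apply $\Phi_k$ to the vertices of the preimage of $L$ in $\R^3$, and join consecutive images by segments. The resulting configuration is $\gamma_k$-invariant. In a fixed compact neighbourhood of one period of each component, it converges to the preimage of $L$. Thickness is invariant under similarities. So for large $k$ we get a $\frac12$-thick link of polygons, isotopic to the image of $L$.

It remains to remove the twists. Choose an edge of each polygon, with unit direction $e$. Let $u$ be a unit normal vector, and let $v$ be $u$ rotated about $e$ by an angle $t\in[-\pi/2,\pi/2]$. Replace a piece of the edge of length $3/10$ by the path whose successive steps are one tenth of
$$e,\quad u,\quad v,\quad e,\quad -(u+v),\quad e.$$
Its angles are at least $\pi/2$, and its non-adjacent edges are at least $1/10$ apart. The coordinate along $e$ never decreases, so the path is unknotted. The directions $e,u,v,e$ bound a spherical triangle of signed area $\pm t$, and the remaining turns retrace themselves. So the twist changes by $\pm t$, with a fixed sign.

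We insert two such paths in the middle of the chosen edge. For a suitable $t$ the polygon is then untwisted. The new link $K_k$ is $\eta$-thick for a universal $\eta$, and its isotopy class is unchanged. This proves (1).

For (2), carry the framing given by $L^*$ to $K_k$ by $\Phi_k$ and the above isotopies. Since $L_1-L_2$ bounds inside $\T\times[-H,H]$, the self-linking number of this framing is $\lk(L,L^*)$. Along each unmodified edge this framing is nearly constant, and the parallel framing is constant. At each corner, and along each inserted path, one framing turns by a bounded angle relative to the other, because these configurations range over a compact family. So the two framings differ by at most $Cn$ full turns.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{pmain}
By Section \ref{three}(a), there is a link in a thickened torus with hyperbolic exterior $E$, whose components are homotopic to the $y$-circle. We take two components for surface groups and one for free groups. After rescaling and an isotopy, it is a lattice link $L$. Let $n$ be its number of edges.

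Let $K_k$ be the links of Lemma \ref{wrap}, with exteriors $E_k$. By Section \ref{three}(b), the $E_k$ are hyperbolic for large $k$, and their volumes take infinitely many values. The links $K_k$ are uniformly thick and have at most $Cn$ edges. So for every $g\geq Cn$, Proposition \ref{build} gives convex cocompact representations $\rho_k$ into $\Sp(1,1)$ of one and the same group. This group is $\pi_1(\Sigma_g)$, or the free group of rank $2g+1$.

The tori in Proposition \ref{build}(2) are incompressible on both sides. By Section \ref{three}(c), the simplicial volume of $Y_{\rho_k}$ is a fixed positive multiple of $\vol(E_k)$. So, along a subsequence, no two of the $Y_{\rho_k}$ are homotopy equivalent. Compact manifolds with homeomorphic interiors have homotopy equivalent boundaries, as one sees by nesting collars of the end. Hence the manifolds $\rh^4/\rho_k(\Gamma)$ are pairwise non-homeomorphic.

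To obtain free groups of even rank, remove two small disjoint half-balls from $\overline M_{\rho_k}$ and glue their faces by an isometry, keeping the manifold oriented. This adds a free factor $\Z$ to the group and a summand $S^1\times S^2$ to the boundary. The simplicial volume does not change.

Finally, the homeomorphism type of $Y_\rho$ is locally constant and $\Aut(\Gamma)$-invariant. So the $\rho_k$ lie in distinct components modulo $\Aut(\Gamma)$. \qed

\subsection{The complex case}\label{cx}
Let $\gamma$ be a dilation of the Heisenberg group. By Section \ref{three}(a), there is a link in $W$ with hyperbolic exterior, having one or two components, each homotopic to the generator. It is isotopic to a smooth Legendrian link \cite[Theorem 3.3.1]{ge}. Lift a component to an arc from $v$ to $\gamma v$. Approximate its projection to the $\zeta$-plane, in position and in direction, by a polygonal arc with the same ends and the same signed area. The horizontal lift of this arc again joins $v$ to $\gamma v$.

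For a close approximation, we get a link of polygons in the same isotopy class. So Proposition \ref{build} applies in the complex case with $E$ hyperbolic.

\subsection{Proof of Corollary \ref{wild}}
In either case, apply Proposition \ref{build} to one polygon with hyperbolic exterior. The group $\Gamma$ is free and convex cocompact, so $\Lambda$ is a Cantor set. The group $\pi_1(S^3\setminus\Lambda)$ is the kernel of $\pi_1(Y_\rho)\to\Gamma$. Since $Y_\rho$ contains an incompressible torus, this kernel is non-trivial. The complement of a tame Cantor set in $S^3$ is simply connected, so $\Lambda$ is wild. \qed

\section{Proof of Theorem \ref{rankone}}\label{prank}
\subsection{Dimension four}
Part (3) for $\rh^4$ follows from the proof of Theorem \ref{main}. Now let $\rho$ be a convex cocompact representation of $\Gamma=\pi_1(\Sigma_g)$ in $\Isom(\ch^2)$, and suppose that $Y_\rho$ is irreducible. Let $V_\rho\subset H_1(\Gamma;\mathbb Q)$ be the subspace spanned by the images of the first homology groups of the hyperbolic pieces in the torus decomposition of $Y_\rho$. This decomposition is unique up to isotopy. So by Section \ref{cc}(a), the subspace $V_\rho$ is locally constant. It is also equivariant under $\Aut(\Gamma)$.

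Let $\rho$ come from the two-component link of Section \ref{cx}. By Proposition \ref{build}(2), the subspace $V_\rho$ is non-zero and has dimension at most two. Its orbit under the integral symplectic group is therefore infinite. So the representations $\rho\circ\varphi$, with $\varphi\in\Aut(\Gamma)$, lie in infinitely many components. They all lift to $\SU(2,1)$. This proves (3).

\subsection{Higher dimensions}
We choose a finite $2$-group $\Theta$ of isometries of $\X$ whose fixed set $\X'$ is a copy of $\rh^4$ or of $\ch^2$, up to scale. We work in the ball models.
\begin{itemize}
\item For $\rh^4\subset\rh^n$, for $\h^1\subset\h^n$, and for $\ch^2\subset\ch^n$ with $n\leq3$, change the sign of the remaining coordinates.
\item For $\rh^4\subset\ch^n$ with $n\geq4$, change the sign of the last $n-4$ coordinates, and use complex conjugation as well.
\item For $\h^1$ in the octonionic hyperbolic plane, change the sign of the second coordinate, and use the involutive automorphism of the octonions whose fixed algebra is $\H$.
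\end{itemize}

The group $\Theta$ acts on $G$ by conjugation, and hence on $\cR=\cR(\Gamma,G)$. A representation in $\cR^\Theta$ preserves $\X'$ and is convex cocompact on it. So we have a continuous restriction map
$$\cR^\Theta\longrightarrow\cR(\Gamma,\Isom(\X')).$$
The one-parameter groups of transvections along geodesics of $\X'$ generate a subgroup of $G$. It is fixed pointwise by $\Theta$, and it is a quotient of $\Sp(1,1)$ or of $\SU(2,1)$. By Proposition \ref{build}(3), all our examples therefore lie in the image of the restriction map. The locally constant invariants used above now divide $\cR^\Theta$ into infinitely many non-empty open and closed sets. Thus $H^0(\cR^\Theta;\Z/2)$ is infinite dimensional, and (1) follows from \eqref{smith}.

For (2), we have $\X'=\rh^4$. By Section \ref{cc}(b), the map $\cR\to Z=\cR/\Aut(\Gamma)$ is a covering of finite dimensional metrizable spaces, and it is $\Theta$-equivariant. The set $\cR^\Theta/\Aut(\Gamma)$ is closed in $Z^\Theta$. It is also open there, because each point of $\cR^\Theta$ has a $\Theta$-invariant neighbourhood that embeds in $Z$. On this set, the homeomorphism type of $(\partial\X'\setminus\Lambda)/\rho(\Gamma)$ is locally constant and takes infinitely many values. So $H^0(Z^\Theta;\Z/2)$ is infinite dimensional, and \eqref{smith} gives (2). \qed

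\section{Proof of Theorem \ref{bilinear}}\label{pbil}
\subsection{Linking numbers for elementary groups}
Let $P$ be a non-trivial discrete torsion-free subgroup of $\Isom_0(\rh^4)$ that fixes $\infty$. Either $P$ acts on $\Omega=\R^3$ by Euclidean isometries (the parabolic case), or it is generated by an expanding similarity (the loxodromic case). In the second case we put the fixed point at $0$, and $\Omega=\R^3\setminus\{0\}$. For $x\in\Omega$ let
$$r(x)=\inf\{|hx-x|:\ h\in P,\ h\neq1\}.$$
It is enough to take the infimum over elements of ratio at most one. If $h$ has ratio $\lambda$, then $r(hx)=\lambda r(x)$. A ball about $x$ of radius less than $r(x)/2$ is disjoint from its translates. In the loxodromic case $r(x)\leq|x|$. A segment with initial point $x$ is \emph{short} if its length is at most $r(x)/100$.

\begin{lemma}\label{link}
Let $c_1,c_2$ be disjoint null-homologous $1$-cycles in $\Omega/P$ that are sums of $n_1$ and $n_2$ short segments. Then $|\lk(c_1,c_2)|\leq Cn_1n_2$, where $C$ does not depend on $P$.
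\end{lemma}
\begin{proof}
Suppose first that $P$ is not cyclic. By the classification of orientable flat $3$-manifolds, it has a translation subgroup of index at most six. Lifting the cycles, we may assume that $P$ is a lattice of rank two or three. A reduced basis of a lattice is orthogonal up to bounded distortion. So, after a linear change of coordinates, $P$ is $\Z^2$ or $\Z^3$ and the segments have bounded length. In rank two, we also compress the third coordinate until both cycles lie within distance one of $\R^2/\Z^2$.

Using $O(n_1)$ triangles of bounded size, push $c_1$ into the $1$-skeleton of the standard one-vertex cell structure of the torus. A null-homologous cellular cycle in this structure is zero. So $c_1$ bounds a sum of $O(n_1)$ triangles of bounded size. In general position, each of them meets each segment of $c_2$ a bounded number of times. This proves the lemma in this case.

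\medskip Now let $P$ be cyclic. For disjoint oriented segments $e,e'$, consider the Gauss integral
$$\omega(e,e')=\frac1{4\pi}\int_e\int_{e'}\frac{\det(p-q,dp,dq)}{|p-q|^3}.$$
It is symmetric and invariant under similarities. It satisfies $|\omega|\leq\frac12$ and $|\omega|\leq|e||e'|/\mathrm{dist}(e,e')^2$. For segments with disjoint images in $\Omega/P$, the series $I(e,e')=\sum_{h\in P}\omega(e,he')$ converges absolutely. It is symmetric, and $P$-invariant in each variable.

Lifting the triangles of a chain bounded by $c_i$, we see that $c_i$ is the projection of a polygonal cycle $\tilde c_i$ that bounds in $\Omega$. In general position,
$$\lk(c_1,c_2)=\sum_{h\in P}\lk(\tilde c_1,h\tilde c_2)=I(\tilde c_1,\tilde c_2).$$
Segments that cancel under the projection also cancel in $I$. So it suffices to prove that $|I(e,e')|\leq C$ for short segments $e,e'$. Let $x$ and $y$ be their initial points.

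\smallskip\emph{Step 1: normalization.} In the loxodromic case, call $h$ \emph{near} if $|x|/4\leq|hy|\leq4|x|$, and \emph{far} otherwise. In the parabolic case every $h$ is called near. For far $h$,
\begin{equation}\label{far}
|\omega(e,he')|\leq C\,\frac{|e|}{|x|}\,\frac{|e'|}{|y|}\,\min\Big(\frac{|hy|}{|x|},\frac{|x|}{|hy|}\Big).
\end{equation}
If the generator has ratio at least two, these terms have a bounded sum and at most five elements are near. So we may assume that the ratio lies in $[1,2]$.

By symmetry, assume that $r(x)/|x|\leq r(y)/|y|$ in the loxodromic case, and that $r(x)\leq r(y)$ in the parabolic case. Replace $e'$ by a translate so that $y$ is the closest to $x$ of the near points $hy$. Put $r=r(y)$. For near $h$ we then have $|e|+|he'|\leq r/5$.

Write $\R^3=\R\times\C$ so that every $h\in P$ has the form $(\xi,\zeta)\mapsto(|\mu|\xi+\tau,\mu\zeta)$. Here $|\mu|=1$ in the parabolic case, and $\tau=0$ in the loxodromic case. Let $b$ be the distance from $y$ to the axis $\R\times\{0\}$. The near points $hy$ are $r/16$-separated. They lie on a cylinder or cone of revolution, possibly degenerate, within distance $16b$ of the axis. So the number of them in any ball of radius $s\geq r$ is at most
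\begin{equation}\label{count}
C\,\frac sr\Big(1+\frac{\min(s,b)}r\Big).
\end{equation}

\smallskip\emph{Step 2: terms estimated by their absolute values.} In the loxodromic case, an element of $P$ carries each shell $\{2^j|x|\leq|q|<2^{j+1}|x|\}$ into the near region. So by \eqref{count}, each shell contains at most $C(|y|/r)^2$ orbit points. By \eqref{far}, the far terms of this shell contribute at most $C2^{-|j|}$. Their total is bounded.

Put $s_0=\max(r,|x-y|)$ and $s(h)=|hy-y|$. By the choice of $y$, every near term is at most $Cr^2/s_0^2$. So by \eqref{count}, the near terms with $s(h)\leq5s_0$ have a bounded sum. A near term with $s(h)>5s_0$ is at most $Cr^2/s(h)^2$. Those with $s\leq s(h)<2s$ therefore contribute at most $C(r+b)/s$. Summing over dyadic $s$, we see that the near terms with $s(h)>\max(5s_0,b/12)$ have a bounded sum.

\smallskip\emph{Step 3: cancellation.} If $s(h)\leq b/10$, the linear part $h'$ of $h$ satisfies
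$$\|h'-1\|=|\mu-1|\leq s(h)/b\leq1/10.$$
Also $y-h^{-1}y=-(h')^{-1}(y-hy)$, so that $s(h^{-1})=s(h)/|\mu|$. Let $P_0$ be the set of $h$ for which both $s(h)$ and $s(h^{-1})$ lie in $(4s_0,b/10]$. It is closed under inversion and consists of near elements. All terms outside $P_0$ were estimated in Step 2.

Let $u,v$ be the vectors of the segments $e,e'$. Let $h\in P_0$ and $s=s(h)$. In the integral for $\omega(e,he')$, we have $p-q=y-hy+O(s_0)$ and $h'v=v+O(rs/b)$. Hence
$$\omega(e,he')=\frac{\det(y-hy,u,v)}{4\pi s^3}+O\Big(\frac{r^2s_0}{s^3}+\frac{r^2}{bs}\Big).$$
Since $y-h^{-1}y=-(y-hy)+O(s^2/b)$, the main terms for $h$ and $h^{-1}$ cancel up to $O(r^2/(bs))$. By \eqref{count}, a dyadic range of $s$ contains at most $C(s/r)^2$ elements. So the sum over $P_0$ is at most $C\sum(s_0/s+s/b)$, taken over dyadic $s$ between $s_0$ and $b$. This is bounded.
\end{proof}

\subsection{Choice of cycles}
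For $q\in M$, let $\iota(q)$ be the length of a shortest essential loop based at $q$. The function $\iota$ is $2$-Lipschitz.

\begin{lemma}\label{cycle}
Let $\delta>0$ be small and let $f:\Sigma_g\to M$ be continuous. Then $f_*[\Sigma_g]$ is represented by a sum of at most $C(\delta)g$ geodesic triangles of diameter at most $\delta$, and of annuli that lie in $\{\iota\leq3\delta\}$ and are bounded by edges of these triangles.
\end{lemma}
\begin{proof}
Deroin and Tholozan \cite[Theorem A]{dt} proved the following. For every representation of $\pi_1(\Sigma_g)$ in the isometry group of a complete simply connected manifold of curvature at most $-1$, there are a Fuchsian representation and an equivariant $1$-Lipschitz map from $\rh^2$ to that manifold. Since $M$ is aspherical, we may thus assume that $f$ is $1$-Lipschitz for a hyperbolic metric on $\Sigma_g$.

Around each simple closed geodesic shorter than $\delta/2$, remove the collar bounded by equidistant curves of length $\delta$. The rest of the surface has area at most $4\pi(g-1)$, and its geometry is bounded in terms of $\delta$. Triangulate it with at most $C(\delta)g$ triangles of diameter less than $\delta$, and straighten their images. The straightening moves points by at most $\delta$. We add its tracks along the boundary curves to the images of the collars.

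A collar is foliated by loops of length at most $\delta$. If their images are essential, the resulting annulus lies in $\{\iota\leq3\delta\}$. Otherwise the annulus lifts to $\rh^4$. We then replace it by small cones over its two boundary polygons. This does not change the homology class, and adds one triangle for each boundary edge.
\end{proof}

\subsection{The thick part}
Let $\varepsilon\leq1$ be a Margulis constant for $\rh^4$. Put $\kappa=\varepsilon^2/64$ and $\delta=\kappa/1000$. Let $z_1,z_2$ be the cycles given by Lemma \ref{cycle} for $f_1,f_2$, perturbed into general position.

Each component $T$ of $\{\iota<\varepsilon\}$ is also the $\varepsilon$-thin part of $\rh^4/P$, for an elementary subgroup $P$ of $\pi_1(M)$, see \cite{bo}. Call $T$ \emph{deep} if it meets $\{\iota\leq\varepsilon/4\}$. For deep $T$, let $z_i^T$ be the sum of the triangles and annuli of $z_i$ that meet $T\cap\{\iota\leq\varepsilon/2\}$. These lie in $T$. Let $n_i^T$ be the number of triangles among them, so that $\sum_Tn_i^T\leq Cg_i$.

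Every annulus belongs to some $z_i^T$. The triangles that belong to no $z_i^T$ lie in $\{\iota>\varepsilon/4\}$. Such a triangle misses all annuli. It meets any triangle of the other cycle at most once, since two such triangles that meet lie in an embedded ball. Therefore
\begin{equation}\label{thick}
\Big|z_1\cdot z_2-\sum_Tz_1^T\cdot z_2^T\Big|\leq Cg_1g_2.
\end{equation}

\subsection{The thin part}
Fix a deep $T$. We work in $\rh^4/P$, with $P$ normalized as in Lemma \ref{link}. The cycle $\partial z_i^T$ is a sum of at most $3n_i^T$ edges. Each of them also lies on a triangle outside $z_i^T$, so $\iota>\varepsilon/2$ along it.

We claim that $r(x)\geq\kappa t$ for every point $(x,t)\in\R^3\times\R_+$ on a lift of such an edge. Let $h\in P\setminus\{1\}$ have ratio $\lambda\leq1$, and let $d_h$ be its displacement at $(x,t)$. Then
\begin{equation}\label{disp}
\frac\varepsilon2\leq2\sinh\frac{d_h}2=\frac1{\sqrt\lambda}\sqrt{\frac{|hx-x|^2}{t^2}+(1-\lambda)^2}.
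\end{equation}
If $1-\lambda\leq\varepsilon/8$, this gives $|hx-x|\geq\varepsilon t/4$. Otherwise $P$ is loxodromic. Its closed geodesic has length at most $\varepsilon/4$, so $(x,t)$ is at distance at least $\varepsilon/8$ from the axis. Hence $|x|\geq\varepsilon t/8$, and $|hx-x|\geq(1-\lambda)|x|\geq\kappa t$. This proves the claim.

It follows that the vertical projection $c_i$ of $\partial z_i^T$ to $\Omega/P$ is a sum of short segments. Let $w_i$ be the sum of the vertical strips between the edges and their projections, oriented so that $\partial(z_i^T+w_i)=c_i$. By general position, $c_1$ and $c_2$ are disjoint, and so are $w_1$ and $w_2$.

The manifold $(\rh^4\cup\Omega)/P$ is either $S^1\times B^3$ or $(\Omega/P)\times[0,\infty)$. In both cases the inclusion of the boundary is an isomorphism on $H_1$, and the intersection form on $H_2$ vanishes. So the $c_i$ are null-homologous in $\Omega/P$, and
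$$(z_1^T+w_1)\cdot(z_2^T+w_2)=\pm\lk(c_1,c_2).$$

By the formula in \eqref{disp}, displacements do not decrease as $t$ decreases. So the strips miss the annuli. Suppose that a lift of a triangle meets a lift of a strip, at a point below the point $(x,t)$ of its upper edge. Then both lifts project into the ball of radius $2\delta t$ about $x$. By the claim, this ball is disjoint from its translates. So no other lift of the strip meets this lift of the triangle. Both are totally geodesic, so they meet only once.

Together with Lemma \ref{link}, this gives
$$|z_1^T\cdot z_2^T|\leq|\lk(c_1,c_2)|+6n_1^Tn_2^T\leq Cn_1^Tn_2^T.$$
Summing over $T$ and using \eqref{thick}, we get $|z_1\cdot z_2|\leq Cg_1g_2$. This proves the theorem. \qed

\section{Proof of Theorem \ref{quadratic}}\label{pquad}
The upper bound is a case of Theorem \ref{bilinear}. For the lower bound, we construct a lattice link with $a=4$ that has $O(m)$ edges and self-linking number of order $m^2$.

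Let $e_x,e_y$ be the horizontal unit vectors. Let $u_1,\dots,u_q$, where $q=4m-1$, be the sequence consisting of $m$ copies of $e_x$, then $m$ copies of $e_y$, then $m$ copies of $-e_x$, and then $m-1$ copies of $-e_y$. Start at the origin. For each $j$ in turn, take two steps in the direction $u_j$, one step up, two more steps in the direction $u_j$, and one more step up. Call this the $j$-th \emph{stage}. It projects to a closed loop in $\T$ of class $u_j$.

After the last stage, take two horizontal steps to the column over $(1,1)$ and descend to height $-1$. Then take two horizontal steps back, and one step up to the origin. Each height contains at most one horizontal arc of this curve, and the stages miss the column over $(1,1)$. So we get an embedded curve $L_1$, of class $\sum u_j=e_y$. Let $L_2$ be a $y$-circle at height $-2$, and let $L=L_1-L_2$.

Up to sign, $\lk(L,L^*)$ is the signed number of crossings in the projection to $\T$ at which $L^*$ lies above $L$. The $j$-th stage of $L^*$ lies above the $i$-th stage of $L$ if $i<j$, and below it if $i>j$. For $i=j$ their projections are disjoint. The eight horizontal edges outside the stages account for $O(m)$ crossings. Hence
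$$\pm\lk(L,L^*)=\sum_{i<j}\det(u_i,u_j)+O(m).$$
The sum equals $m^2-m(m-1)+m^2+m(m-1)=2m^2$.

Now apply Lemma \ref{wrap}, for one large $k$, and then Proposition \ref{build}. For every $g\geq Cm$ we obtain a convex cocompact representation $\pi_1(\Sigma_g)\to\Sp(1,1)$ with
$$|[\Sigma_g]\cdot[\Sigma_g]|=4m^2+O(m).$$
Taking $m=\lfloor g/C\rfloor$ completes the proof. \qed

\begin{thebibliography}{99}
\bibitem{agg} S. Anan'in, C. H. Grossi and N. Gusevskii, \emph{Complex hyperbolic structures on disc bundles over surfaces}, Int. Math. Res. Not. (2011); arXiv:math/0511741.
\bibitem{ac} J. W. Anderson and R. D. Canary, \emph{Algebraic limits of Kleinian groups which rearrange the pages of a book}, Invent. Math. 126 (1996), 205--214.
\bibitem{be} I. Belegradek, \emph{Intersections in hyperbolic manifolds}, Geom. Topol. 2 (1998), 117--144.
\bibitem{bc} M. Bestvina and D. Cooper, \emph{A wild Cantor set as the limit set of a conformal group action on $S^3$}, Proc. Amer. Math. Soc. 99 (1987), 623--626.
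\bibitem{bo} B. H. Bowditch, \emph{Geometrical finiteness with variable negative curvature}, Duke Math. J. 77 (1995), 229--274.
\bibitem{br} G. E. Bredon, \emph{Introduction to compact transformation groups}, Academic Press, 1972.
\bibitem{cm} R. D. Canary and D. McCullough, \emph{Homotopy equivalences of 3-manifolds and deformation theory of Kleinian groups}, Mem. Amer. Math. Soc. 172 (2004), no. 812.
\bibitem{dt} B. Deroin and N. Tholozan, \emph{Dominating surface group representations by Fuchsian ones}, Int. Math. Res. Not. (2016), 4145--4166.
\bibitem{dg} F. Dutenhefner and N. Gusevskii, \emph{Complex hyperbolic Kleinian groups with limit set a wild knot}, Topology 43 (2004), 677--696.
\bibitem{ge} H. Geiges, \emph{An introduction to contact topology}, Cambridge University Press, 2008.
\bibitem{gk} K. Gongopadhyay and S. B. Kalane, \emph{Quaternionic hyperbolic Fenchel-Nielsen coordinates}, Geom. Dedicata 199 (2019), 247--271.
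\bibitem{glt} M. Gromov, H. B. Lawson and W. Thurston, \emph{Hyperbolic 4-manifolds and conformally flat 3-manifolds}, Publ. Math. IH\'ES 68 (1988), 27--45.
\bibitem{gw} O. Guichard and A. Wienhard, \emph{Anosov representations: domains of discontinuity and applications}, Invent. Math. 190 (2012), 357--438.
\bibitem{jo} T. J{\o}rgensen, \emph{On cyclic groups of M\"obius transformations}, Math. Scand. 33 (1973), 250--260.
\bibitem{ka1} M. Kapovich, \emph{Flat conformal structures on 3-manifolds, I: Uniformization of closed Seifert manifolds}, J. Differential Geom. 38 (1993), 191--215.
\bibitem{ka2} M. Kapovich, \emph{Intersection pairing on hyperbolic 4-manifolds}, MSRI preprint, 1992; arXiv:2510.16848.
\bibitem{ka3} M. Kapovich, \emph{Kleinian groups in higher dimensions}, Progr. Math. 265, Birkh\"auser; arXiv:math/0701370.
\bibitem{ku} N. H. Kuiper, \emph{Hyperbolic 4-manifolds and tesselations}, Publ. Math. IH\'ES 68 (1988), 47--76.
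\bibitem{ma} S. Matsumoto, \emph{Foundations of flat conformal structure}, Adv. Stud. Pure Math. 20 (1992), 167--261.
\bibitem{my} R. Myers, \emph{Excellent 1-manifolds in compact 3-manifolds}, Topology Appl. 49 (1993), 115--127.
\bibitem{pp} J. R. Parker and I. D. Platis, \emph{Complex hyperbolic Fenchel-Nielsen coordinates}, Topology 47 (2008), 101--135.
\bibitem{so} T. Soma, \emph{The Gromov invariant of links}, Invent. Math. 64 (1981), 445--454.
\bibitem{th} W. P. Thurston, \emph{The geometry and topology of three-manifolds}, Princeton lecture notes, 1978--1981.
\end{thebibliography}

\end{document}
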